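# The Sample Complexity of Exactly Truthful Multi-Item Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cole and Roughgarden showed that polynomially many samples suffice to learn a truthful, $(1-\varepsilon)$-optimal single-item auction for regular distributions. We prove this for any number of items and additive bidders, with exact dominant-strategy truthfulness. In contrast to the single-item case, regularity cannot be replaced by boundedness: independent values in $[0,1]$ require exponentially many samples. We also answer the three open problems of Gonczarowski and Weinberg for additive bidders. Exact Bayesian truthfulness is achievable with polynomially many samples. Approximate dominant-strategy truthfulness cannot be made exact at a polynomially small loss, even with two bidders, two items and a known prior.

## 1. Introduction

### Model

There are $n$ additive bidders and $m$ items. The $d=nm$ values $v_{ij}$ are independent, with joint law $D$. An auction maps each bid profile $v\in\mathbb R_+^d$ measurably to probabilities $x_{ij}(v)$, with $\sum_i x_{ij}\le1$, and expected payments $p_i(v)$. Bidder $i$ has utility $v_i\cdot x_i-p_i$.

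An auction is **IR** if honest bidding gives nonnegative utility at every profile. It is **$\delta$-DSIC** if no misreport gains more than $\delta$, whatever the others bid. It is **$\delta$-BIC** if this holds on average over honest opponents. We omit $\delta$ when it is $0$.

**Truthful** means DSIC and IR. We write $\mathrm{OPT}(D)$ for the supremum of expected revenue over all truthful auctions, including randomized ones. As in [CR], a distribution is **regular** if it has a positive density $f$ on an interval and $v-(1-F(v))/f(v)$ is nondecreasing. It may be unbounded.

### Previous results

For one item, Cole and Roughgarden [CR] proved polynomial sample complexity and asked for multi-parameter analogues. Guo, Huang and Zhang [GHZ] obtained the tight single-item bounds: $\tilde\Theta(n\varepsilon^{-3})$ for regular values, and $\tilde\Theta(n\varepsilon^{-2})$ for additive error with values in $[0,1]$.

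With several bidders and items, the known results give up one of three things.

* **Near-optimality.** Truthful auctions earning a constant fraction of the optimum are learnable [MR, GK, CD].
* **Exact truthfulness.** For bounded values, Gonczarowski and Weinberg [GW] learn approximately BIC or approximately DSIC auctions with additive loss $\varepsilon$; see also [BCD]. They obtain exact truthfulness for a single bidder and for single-parameter bidders.
* **Polynomial sample size.** Approximate BIC can be made exact [DW, RW, COVZ], using a number of samples exponential in $m$.

The exponential lower bound of Dughmi, Han and Nisan [DHN] uses correlated values.

The paper [GW] poses three open problems. Problem 1, which it calls the main one, asks whether approximate BIC can be made exact with polynomially many samples. Problem 2 asks whether $\delta$-DSIC revenue exceeds DSIC revenue by at most $\mathrm{poly}(\delta)$. Problem 3 asks for a transformation from $\delta$-DSIC to DSIC with such a loss. All three are posed even for additive bidders, and to my knowledge all have remained open.

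### New results

**Theorem 1.** There is a learner that takes $\tilde O\big((nm)^{42}\varepsilon^{-14}\log(1/\delta)\big)$ samples and always outputs a truthful auction. If all marginals of $D$ are regular, then with probability at least $1-\delta$ this auction earns at least $(1-\varepsilon)\mathrm{OPT}(D)$.

**Theorem 2.** There is $c>0$ such that the following holds for all large $n$, with $n$ bidders and $n$ items. For every learner that takes at most $2^{n^c}$ samples and outputs a truthful auction, there is a product distribution $D$ with values in $[0,1]$ on which, with probability at least $9/10$, the output earns less than $\mathrm{OPT}(D)-1/n$.

Together with [GW], this separates exact from approximate truthfulness exponentially.

**Theorem 3.** There is $c>0$ such that, for every small $\delta>0$, there are independent values in $[0,1]$ for two bidders and two items on which an IR, $\delta$-DSIC auction earns at least $\mathrm{OPT}+c/\log^2(1/\delta)$.

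This answers Problems 2 and 3 negatively.

**Theorem 4.** There is an IR mechanism that draws $\mathrm{poly}(n,m,1/\varepsilon)$ samples and, for every product distribution on $[0,1]^d$, is exactly BIC and earns within $\varepsilon$ of the optimal BIC and IR revenue.

As in earlier exact reductions, bidders do not see the samples, and the expectations include them. An IR, $\delta$-BIC auction beats the BIC optimum by at most $2n\sqrt{m\delta}$ ([RW]; see [GW, Theorem 2]). So Theorem 4 answers Problem 1 positively for additive bidders.

As in [GW], the upper bounds concern samples and not running time. I have not optimized the exponents.

### Standard facts

* **Normalization.** Subtracting $p_i(0,v_{-i})\le0$ from $i$'s payments preserves truthfulness and makes them nonnegative.
* **Extension.** A mechanism on a finite product of type spaces extends to all bids. A bidder gets nothing if another bidder is outside his type space. A lone outside bidder takes her favorite option from her menu, or walks away. This preserves IR and $\delta$-DSIC.
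* **Translation.** Adding a constant $c$ to $v_{ij}$, and $cx_{ij}$ to $p_i$, preserves all utilities.
* **Weak monotonicity.** With the other bids fixed, DSIC gives $(v_i'-v_i)\cdot(x_i(v_i')-x_i(v_i))\ge0$.

Weak monotonicity has a consequence used in both lower bounds.

**Step rule.** Suppose $x_i(v_i)$ and $x_i(v_i')$ are within $e$ of $a+tg$ and $a+t'g$, respectively, in every coordinate where the two types differ. If $g\cdot(v_i'-v_i)\ge c\|v_i'-v_i\|_1>0$, then $t\le t'+2e/c$.

Two product distributions are **$\kappa$-close** if their marginal distribution functions differ by at most $\kappa$ everywhere. By the Dvoretzky–Kiefer–Wolfowitz (DKW) inequality, the product of the empirical marginals of $O(\kappa^{-2}\log(d/\delta))$ samples is $\kappa$-close to $D$ with probability $1-\delta$. Other notation is local to each section.

## 2. Regular distributions: proof of Theorem 1

Letting each bidder choose her best option from an approximately truthful auction restores incentives, but it may oversell items. We avoid this by first making the allocation continuous. The tool is a random dilation of the bids, which preserves incentives and barely changes a truncated regular distribution.

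### 2.1 Distributions stable under dilation

Let $B=\prod_a[0,b_a]$, where $a$ ranges over bidder–item pairs and $b_a\le1$. Call $y_a=b_a-v_a$ the **depth** of $v_a$. A product distribution $P$ on $B$ is **$L$-stable** if each depth $Y$ satisfies
$$\mathrm{TV}(Y,\lambda Y)\le L(1-\lambda)\qquad(0<\lambda\le1).$$
Let $\mathrm{OPT}_B(P)$ be the optimum over truthful auctions on $B$.

**Proposition 5.** Let $L\ge1$ and $0<\beta<1/10$. There is $\kappa=\Omega\big(\beta^3/(L\log(dL/\beta))\big)$ with the following property. From a product distribution $\hat P$ on $B$ one can construct a truthful auction on $\mathbb R_+^d$ that earns at least $\mathrm{OPT}_B(P)-O(d^3\beta)$ on every $L$-stable $P$ that is $\kappa$-close to $\hat P$.

*Proof.* Set
$$s=\beta/L,\quad \gamma=\beta s,\quad J=\lceil1/\beta\rceil,\quad 1/\rho=\lceil(60m)^2(\beta\gamma)^{-4}\rceil,$$
$$\Lambda=(J+1)\ln(1/\rho),\qquad \kappa=\gamma/(2\Lambda).$$
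Since $\Lambda\le3\rho^{-1/2}/\beta$, we have
$$18m\rho\Lambda<\beta\gamma^2.\tag{1}$$

**Step 1: find a nearly empty range of depths.** By pigeonhole, choose $\sigma\in\{\rho,\dots,\rho^J\}$ and $\tau=\rho\sigma$ with $\sum_a\hat P(\tau<y_a<\sigma)\le d\beta$. Then
$$\sum_aP(\tau<y_a<\sigma)\le2d\beta.\tag{2}$$

Let the $\lambda_a$ be independent, with $\ln\lambda_a$ uniform on $[-s,0]$. Let $A_\lambda$ multiply each depth $y_a$ by $\lambda_a$. Let the random map $\mathsf K$ set all depths below $\sigma$ to zero and then apply $A_\lambda$. Write $Q,\hat Q$ for the images of $P,\hat P$ under $\mathsf K$.

In each coordinate, the atoms of $Q$ and $\hat Q$ at depth zero differ by at most $\kappa$. On positive depths, the log-depth under $Q$ has density
$$z\mapsto s^{-1}P(y\ge\sigma,\ z\le\ln y\le z+s).$$
This is supported on an interval of length at most $\Lambda$, and differs from the corresponding density for $\hat Q$ by at most $2\kappa/s$. Hence $\mathrm{TV}(Q,\hat Q)\le d\beta$.

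**Step 2: optimize with a small incentive error.** Call an auction on $B$ *nearly truthful* if no bidder can gain more than $2m\tau$ by misreporting or walking away. Among those with payments in $[0,m]$, choose $(\hat x,\hat p)$ with revenue on $\hat Q$ within $\beta$ of the supremum. We claim that
$$\mathbb E_Q\sum_i\hat p_i\ge \mathrm{OPT}_B(P)-O(d^2\beta).\tag{3}$$

Put $\phi(y)=y\mathbf 1[y>\tau]$, and let $P'$ be the image of $P$ when $\phi$ is applied to every depth. Take any normalized truthful auction on $B$. Before running it, replace each zero depth by an independent draw from its marginal conditioned on $y\le\tau$. (Leave it unchanged if that event is null.) No coordinate moves by more than $\tau$, so the result is nearly truthful. It earns on $P'$ what the original earns on $P$.

The map $\mathsf K$ agrees with $y\mapsto\phi(\lambda y)$ unless $\tau<y<\sigma$. Stability and (2) therefore give $\mathrm{TV}(P',Q)\le3d\beta$. Total payments are at most $d$, so (3) follows.

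**Step 3: smooth.** Define
$$\bar x_{ij}(v)=\mathbb E\big[\lambda_{ij}\hat x_{ij}(A_\lambda v)\big],\qquad
\bar p_i(v)=\mathbb E\Big[\hat p_i(A_\lambda v)-\sum_j(1-\lambda_{ij})b_{ij}\hat x_{ij}(A_\lambda v)\Big].$$
We have $(A_\lambda v)_a=\lambda_av_a+(1-\lambda_a)b_a$. So the utility of type $v_i$ reporting $w_i$ is the average utility, in $(\hat x,\hat p)$, of type $A_\lambda v_i$ reporting $A_\lambda w_i$. Thus $(\bar x,\bar p)$ is nearly truthful.

Call two depths in $\{0\}\cup[\sigma,1]$ *close* if both are zero, or if both are positive and $|\ln(y/y')|\le\gamma$. Close depths satisfy $\mathrm{TV}(\lambda y,\lambda y')\le\gamma/s=\beta$.

**Step 4: discourage large lies.** We mix in a strictly truthful mechanism, an idea used for example in [NST]. For each $a=(i,j)$, offer item $j$ to bidder $i$ at price $b_a-\xi$, where $\ln\xi$ is uniform on $[-\Lambda,0]$.

Suppose depths $y,y'\in\{0\}\cup[\sigma,1]$ are not close. In this offer, reporting $y'$ in place of $y$ loses
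$$\frac1\Lambda\int|\xi-y|\,\frac{d\xi}{\xi}\ \ge\ \frac{\gamma^2\sigma}{3\Lambda},\tag{4}$$
where the integral is over $\xi\in[e^{-\Lambda},1]$ between $y$ and $y'$. Indeed, this range contains $[y,ye^\gamma]$ or $[ye^{-\gamma},y]$ if $y>0$, and contains $[\sigma e^{-\gamma},\sigma]$ if $y=0$.

Let $M^+$ be $(\bar x,\bar p)$ plus $\beta$ times these offers, with an additional rebate of $\beta$ to each bidder. We ignore supply for the moment.

**Step 5: let bidders choose.** A bid is *good* if it lies in the box and has no depth in $(\tau,\sigma)$. Round a good bid $v_i$ to $[v_i]$ by sending depths at most $\tau$ to zero and rounding the others down to multiples of $\tau$. The rounded bids form a finite set $\Gamma_i$, with depths in $\{0\}\cup[\sigma,1]$.

If some other bid is not good, bidder $i$ gets and pays nothing. Otherwise she receives her favorite among the null option and the options $M_i^+(w_i,[v_{-i}])$, $w_i\in\Gamma_i$. Her menu does not depend on her bid, so this rule is exactly truthful.

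Suppose all bids are good. The option $[v_i]$ has utility at least $\beta-4m\tau>0$, so $i$ chooses some $w_i\in\Gamma_i$. For the type $[v_i]$, this option is at most $4m\tau$ worse than her own. If $w_i$ and $[v_i]$ were not close in some coordinate, (4) would give $\beta\gamma^2\sigma/(3\Lambda)\le6m\tau$, contradicting (1).

Rounding changes the logarithm of a depth $y\ge\sigma$ by at most $\rho\le\gamma$. So for every $i$, the law of $A_\lambda(w_i,[v_{-i}])$ is within total variation $2d\beta$ of the *same* law, that of $\mathsf Kv$. Since $\hat x$ is feasible, each item is allocated at most $1+3d^2\beta$ times. Also, the total payment is at least $\mathbb E\sum_i\hat p_i(\mathsf Kv)-O(d^2\beta)$.

If some bid is not good, at most one bidder is served, and the same supply bound holds. Divide all allocations and payments by $1+3d^2\beta$ and normalize. The result is feasible and truthful, and (2) and (3) give the revenue bound. ∎

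### 2.2 Truncation

Let $D$ have regular marginals, and let $r=\max_a\sup_t t\Pr[v_a\ge t]$. Then $\mathrm{OPT}(D)\ge r$. Let $q\le1/4$, and take caps $b_a$ with
$$q_a:=\Pr[v_a>b_a]\in[q/2,2q].$$
Let $P$ be the law of $v^b=(\min(v_a,b_a))_a$ on the box $B=\prod_a[0,b_a]$. Note that $b_a\le2r/q$, and hence $\mathbb E v_a^b\le r\ell$, where $\ell=1+\ln(2/q)$.

**Lemma 6.**

(a) $P$ is $(6/q)$-stable.

(b) A normalized truthful auction earns on $D$ at least its revenue on $P$ minus $2d^2q\ell r$.

(c) $\mathrm{OPT}_B(P)\ge\mathrm{OPT}(D)-O(d^3q\ell r)$.

*Proof.* Regularity says that the revenue curve $R(z)=zF^{-1}(1-z)$ is concave.

(a) The function $w\mapsto wR(1/w)$ is concave and increasing, so its inverse $1/(1-F)$ is convex. Thus $G(y)=1/\Pr[v_a\ge b_a-y]$ is convex and nonincreasing, with $G\ge1$ and $G(0)=1/q_a$.

The depth $Y$ has an atom at zero and density $h=-G'/G^2$ elsewhere. Put $u=(1-\lambda)/q_a$. Convexity gives $-G'(\lambda y)\ge-G'(y)$ and $G(\lambda y)\le(1+u)G(y)$. Therefore
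$$\lambda h(\lambda y)\ge\lambda(1+u)^{-2}h(y)\ge(1-3u)h(y).$$
The left side is the density of $Y/\lambda$. Hence $\mathrm{TV}(Y,\lambda Y)=\mathrm{TV}(Y/\lambda,Y)\le3u$.

For the other parts we use a core–tail decomposition, as in [LY]. Let $T=\{a:v_a>b_a\}$.

(b) Suppose $T=\{(i,j)\}$. Monotonicity gives $x_{ij}(v)\ge x_{ij}(v^b)$. The incentive constraint of $v_i^b$ then gives $p_i(v)\ge p_i(v^b)-\sum_{k\ne j}v_{ik}$. Using IR for the other bidders, and when $|T|\ge2$, the loss at every profile is at most $\sum_{a\in T}\sum_{c\ne a}v_c^b$. Take expectations.

(c) Take a normalized truthful auction $M$, and define $M^*$ on $B$ as follows. Bidder $i$ gets nothing if another bidder has a value at its cap. Otherwise she gets her outcome in $M$, and for each of her own capped values $v_{ij}=b_{ij}$ she buys the rest of item $j$ at unit price $b_{ij}$. This is feasible. Honest utilities of a served bidder are unchanged and no misreport improves, so $M^*$ is truthful. We compare $M(v)$ with $M^*(v^b)$. They agree almost surely when $T=\emptyset$.

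*One tail value.* Let $T=\{a\}$ with $a=(i,j)$, and fix the other values $w$. Let $u(t)$ and $x(t)$ be $i$'s utility and her share of $j$ in $M$ when $v_a=t$. The revenue of $M$ is at most $tx(t)-u(t)+\|w\|_1$.

On $t>b_a$, the quantity $tx(t)-u(t)+u(b_a)$ is the payment in a mixture of posted prices, all at least $b_a$. Concavity gives $R(q_a)\ge(1-q_a)R(z)$ for $z\le q_a$, so each such price earns at most $q_a(b_a+r)$. Hence the contribution of $t>b_a$ to the revenue of $M$ is at most
$$q_a\big(b_a-u(b_a)+r+\|w\|_1\big).$$
The auction $M^*$ collects at least $q_a(b_a-u(b_a))$ there. Summed over $a$, the loss is $O(d^2q\ell r)$.

*Several tail values.* A single buyer with independent values, whose monopoly revenues are $r_1,\dots,r_m$, pays at most $m\sum_jr_j$ in expectation. We recall the argument of [HN]. Fix $j$ and the other values $w$. The payment is at most $[tx(t)-u(t)+u(0)]+\|w\|_1$. The bracket is nonnegative with mean at most $r_j$, and $\|w\|_1\Pr[t\ge\max w]\le(m-1)r_j$. Now sum over the index $j$ of the largest value.

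Conditioned on $T$, the values are independent. Their monopoly revenues are at most $r/q_a$ for $a\in T$, and at most $r$ otherwise. So the event $|T|\ge2$ contributes at most
$$m\sum_a\Big(r\Pr[|T|\ge2]+\frac r{q_a}\Pr[a\in T,\ |T|\ge2]\Big)\le4md^2qr.\qquad∎$$

*Proof of Theorem 1.* Choose $q=\tilde\Theta(\varepsilon/d^3)$ so that the losses in Lemma 6 total at most $\varepsilon r/2$. Put $L=6/q$, let $\beta$ be a small constant times $\varepsilon q/d^3$, and take $\kappa$ from Proposition 5. Then $\kappa=\tilde\Omega(\varepsilon^7/d^{21})$ and $\kappa\le q/2$.

Let $b_a$ be the empirical $(1-q)$-quantile. On the DKW event, $q_a\in[q/2,2q]$, and the truncated empirical distribution is $\kappa$-close to $P$. Rescale so that $\max_ab_a=1$, which gives $r\ge q/2$. Proposition 5 then loses at most $\varepsilon r/2$. Given $\kappa$-closeness, every step is deterministic, so it does not matter that the caps depend on the data. ∎

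## 3. Two bidders and two items: proof of Theorem 3

We build a chain of $O(K)$ types across $K$ scales. Exact truthfulness forces nearly the same allocation along the chain, while an incentive error of $4^{-K}$ breaks it. The geometry is inspired by Zhikov's example of the Lavrentiev phenomenon [Z].

### 3.1 A buyer with a segment of optimal mechanisms

Consider one buyer with two independent values, each equal to $L=22$, $M=36$ or $H=57$ with probability $\frac12,\frac16,\frac13$. Let
$$g_{LL}=g_{ML}=\tfrac13(2,3),\qquad g_{LM}=\tfrac29(3,2),$$
and let $g_\omega=0$ for the other types $\omega$.

**Lemma 7.** There are constants $0<\gamma<1/8$ and $c_1>0$ such that every truthful mechanism satisfies
$$\mathbb E\big[p+\gamma(-4,3)\cdot(\mathbf 1-x)\big]\le44-c_1\min_{t\in[0,1]}\max_\omega\|\mathbf 1-x(\omega)-tg_\omega\|_1 .$$
For each $t\in[0,1]$, a truthful mechanism with $x(\omega)=\mathbf 1-tg_\omega$ attains $44$.

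*Proof.* We give a dual flow in the sense of [CDW]. Multiply all probabilities by $252$. Take the IR constraint of $LL$ with weight $252$. Add the following incentive constraints and their mirror images, counting $MM\to LL$ once. Here $\omega\to\omega'$ says that $\omega$ does not gain by reporting $\omega'$.

| $HH\to HM$ | $HM\to HL$ | $HL\to ML$ | $HL\to MM$ | $MM\to ML$ | $MM\to LL$ | $ML\to LL$ |
|---|---|---|---|---|---|---|
| 14 | 28 | 36 | 34 | 33 | 9 | 90 |

The sum is $252\,\mathbb Ep\le\sum_\omega C_\omega\cdot x(\omega)$. Up to mirror images,
$$C_{HH}=(1596,1596),\quad C_{HM}=(798,210),\quad C_{HL}=(2394,532),$$
$$C_{MM}=(14,14),\qquad C_{ML}=C_{LL}=0.$$
The coefficients total $252\cdot44$, so $\mathbb Ep\le44$.

At equality, all types except $LL,ML,LM$ get both items, and the listed constraints are tight. Write $\mathbf 1-x(LL)=(t_1,t_2)$. The utilities are then
$$u(ML)=14(1-t_1),\quad u(MM)=14(2-t_1-t_2),\quad u(HL)=u(MM)+7.$$
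Tightness gives $\mathbf 1-x(ML)=t_2(\frac23,1)$, and symmetrically $\mathbf 1-x(LM)=t_1(1,\frac23)$. Monotonicity between $LL$ and $ML$ gives $3t_1\ge2t_2$. Hence
$$\mathbb E[(-4,3)\cdot(\mathbf 1-x)]=-\tfrac7{18}(3t_1-2t_2)\le0,$$
with equality exactly when $\mathbf 1-x(\omega)=t_2g_\omega$ for all $\omega$.

Both ends of this segment earn $44$. For $t=0$, sell the bundle at $44$. For $t=1$, offer $(\frac13,0)$ at $\frac{22}3$, $(\frac13,\frac59)$ at $\frac{82}3$, and the bundle at $\frac{202}3$. Mixtures give the other $t$.

By Hoffman's bound [H], the objective of a fixed linear program decreases at least linearly with the distance from its optimal set. So for small $\gamma$, the perturbed objective is maximized exactly on the segment. A second application of the bound gives $c_1$. ∎

### 3.2 The instance

Bidder 2 has values $\omega+\mathbf 1$, with $\omega$ as above. Bidder 1 has values
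$$v^0+\theta\big(\tfrac14+a,\ \tfrac14-b\big),\qquad v^0=(1-4\gamma,\,1+3\gamma).$$
Here $\theta$ is a small constant times $K^{-2}$. The variables $a,b$ are independent, and each is zero with probability $0.99$. Otherwise $b$ is uniform on $\{3\cdot4^{-k}:0\le k\le K\}$, and $a$ is uniform on $\{2\cdot4^{-k}:0\le k\le K\}\cup\{a^*\}$, where $a^*=3\cdot4^{1-K}$.

Put $\ell=2a-3b$ and $\ell'=3a-2b$. The only type at which these have strictly opposite signs is $W=(a^*,a^*)$.

**An approximately truthful auction.** Let $t=1$ if $a\ge b$ and $(a,b)\ne W$, and let $t=0$ otherwise. Bidder 2 faces the translated mechanism of Lemma 7 with parameter $t$. Bidder 1 receives $tg_\omega$ and pays $(v^0+\frac\theta4\mathbf 1)\cdot tg_\omega$.

When $g_\omega\ne0$, her utility from $t=1$ is a positive multiple of $\ell$ or $\ell'$. So the auction is IR, and only $W$ can gain by lying. That gain is $O(\theta4^{-K})\le4^{-K}$. The revenue is
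$$46+\tfrac\theta4\,\mathbb E[t]\,\mathbb E[\mathbf 1\cdot g_\omega]\ge46+\theta/8.$$

**Truthful auctions.** For each type $z=(a,b)$, let $t(z)\in[0,1]$ minimize $\max_\omega\|x_1(z,\omega)-tg_\omega\|_1$, and call the minimum $e(z)$. We have
$$p_2+v^0\cdot x_1=2+\big[p_2-\mathbf 1\cdot x_2+\gamma(-4,3)\cdot(\mathbf 1-x_2)\big]-v^0\cdot(\mathbf 1-x_1-x_2).$$
Apply Lemma 7 for each $z$. For some constant $c_2>0$, the revenue is at most
$$46-c_2\,\mathbb Ee+\mathbb E[p_1-v^0\cdot x_1].\tag{5}$$

Let $O=(0,0)$, $P_k=4^{-k}(2,3)$ and $Q_k=4^{-k}(0,3)$. Consider the chain
$$O\to W\to Q_K\to P_{K-2}\to Q_{K-1}\to P_{K-3}\to\dots\to P_0\to Q_1.$$
The steps $O\to W$ and $Q_{k+2}\to P_k$ increase $\ell'$. The steps $W\to Q_K$ and $P_k\to Q_{k+1}$ increase $\ell$. Each increase is at least a constant times the length of the step.

Apply the step rule with $\omega=LM$ and $\omega=LL$, respectively. Each type on the chain has probability $\Omega(K^{-2})$, so
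$$t(O)-t(Q_1)\le O(K^2)\,\mathbb Ee.$$

Type $O$ can imitate $Q_1$. Therefore, at $O$,
$$p_1-v^0\cdot x_1\le\theta\big[\tfrac14\mathbf 1\cdot x_1(O)-(0,\tfrac34)\cdot x_1(Q_1)\big]\le O(\theta K^2)\,\mathbb Ee,$$
because $(\frac14,-\frac12)\cdot g_\omega\le0$ for all $\omega$. By the choice of $\theta$, this is at most $c_2\mathbb Ee$. The other types have total probability at most $0.02$, and IR gives $p_1-v^0\cdot x_1\le3\theta$ for them.

So (5) is at most $46+0.06\,\theta$, and the gap is $\Omega(K^{-2})$. Divide all values by $58$ and take $K=\lceil\log_4(1/\delta)\rceil$. ∎

## 4. The exponential lower bound: proof of Theorem 2

A learner would see the obstructing type $W$ of Section 3. We now use $2^K$ chains, each with its own obstructing type, which may or may not be present. Sections 4.1 and 4.2 show that revenue maximization can simulate the minimization of a flexible penalty. Section 4.3 builds a hard penalty.

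Throughout, $K$ is large and "poly" means $K^{O(1)}$. A **market** has poly many bidders and items. Each bidder is eligible for specified items. Values are independent, finitely supported, possibly negative, and at most poly in absolute value. Mechanisms are truthful on the product of the supports. We may assume payments are at most poly in absolute value, by raising the prices in each menu until some type has zero utility.

Let $X_j=\sum_ix_{ij}$. A **cost** is a function
$$\Phi(X)=\sum_cw_c\max(a_c(X),0)$$
with poly many terms. The weights lie in $[0,\mathrm{poly}]$, and each $a_c$ is affine with integer coefficients of size at most poly. **Profit** is expected revenue minus expected cost.

### 4.1 Simulating costs

Write $\mathrm{osc}(z)=\max_jz_j-\min_jz_j$.

**Lemma 8.** Let $k,w\ge1$ and $0<\pi\le1/4$. There are a number $R$ and a buyer with $k$ independent two-point values in $[0,\mathrm{poly}(k,w,1/\pi)]$, whose lowest type has probability at least $1-\pi$, such that:

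(i) a truthful mechanism that allocates $z$ to the lowest type earns at most $R-w\,\mathrm{osc}(z)$;

(ii) for each $t\in[0,1]$, some truthful mechanism with $z=t\mathbf 1$ earns $R$.

*Proof.* Let $p=\pi/k$ and $L=((1-p)^{-k}-1)/k\ge p$. Each value is $L+1$ with probability $p$, and $L$ otherwise. Selling $t\mathbf 1$ to the lowest type at $kLt$, and the bundle to all other types at $kL+1-t$, is truthful and earns $kL$.

For the upper bound, identify a type with its set $S$ of high values. Let $s_{jl}$ be the probability that type $\{j\}$ does not get item $l$. The lowest type pays at most $L\sum_jz_j$. Type $\{j\}$ can imitate it, so pays at most
$$kL+1-z_j-L\sum_{l\ne j}s_{jl}.$$
A larger type $S\ni j$ can imitate $\{j\}$, so pays at most
$$kL+1-z_j+\sum_{l\in S\setminus\{j\}}s_{jl}.$$

Average the last bound uniformly over $j\in S$, with one exception. For one pair $S$ consisting of a maximizer and a minimizer of $z$, use weights $\frac34$ and $\frac14$. Now take expectations. The coefficient of $s_{jl}$ is at most $\frac34p^2-Lp(1-p)^{k-1}\le0$. The remaining terms are at most $kL-p^2\mathrm{osc}(z)/8$. Multiply all values by $8w/p^2$. ∎

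**Lemma 9.** Given a market with a cost, and $\eta\ge1/\mathrm{poly}$, there is an ordinary auction instance with poly many bidders and items and values in $[0,\mathrm{poly}]$, whose OPT is within $\eta$ of a constant plus the optimal profit. It is obtained by translating values and adding bidders and items. These changes and the constant do not depend on the market's distribution.

*Proof.* **Encoding the cost.** We use variables in $[0,1]$, and equations stating that a sum of distinct variables equals $1$. Begin with the equations $X_j+\bar X_j=1$. With fresh variables we can express:

* the constant $1$, a complement $\bar a$, and hence the constant $0$ and a copy of $a$;
* a half $h_a=a/2$, by $h_a+h'+\bar a=1$ with $h'$ a copy of $h_a$;
* an average $c=(a+b)/2$, by $h_a+h_b+\bar c=1$;
* an inequality $e\le a$, by $e+\bar a+s=1$.

Write $a_c=2^r(A_c-B_c)$, where $2^r\le\mathrm{poly}$ and $A_c,B_c$ are averages of $2^r$ entries from $\{0,1,X_1,X_2,\dots\}$. Compute these averages by binary trees with fresh leaves, each leaf $X_j$ being a complement of $\bar X_j$. Add a variable $e_c\le A_c,B_c$, and put
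$$\Psi=\sum_cw_c2^r(A_c-e_c).$$
For every $X$, some exact solution has $\Psi=\Phi(X)$. Averaging does not amplify errors. So, for some $C\le\mathrm{poly}$, every assignment satisfies
$$\Psi\ge\Phi(X)-C\cdot(\text{total violation of the equations}).\tag{6}$$

No equation contains two of the $\bar X_j$, and every other variable occurs in $O(1)$ equations of length at most three. So the variables other than the $X_j$ can be colored with $O(1)$ colors, with no color repeated in an equation.

**The instance.** Each equation is an item, with $X_j+\bar X_j=1$ being the original item $j$. Each variable $G$ other than the $X_j$ becomes a bidder from Lemma 8. She is eligible for the $k_G$ equations containing $G$, and has $w=2Ck_G$.

Add a large constant $C'\ge C$ to all eligible values. Subtract the coefficient of $G$ in $\Psi$ from $G$'s value for one designated item. Set ineligible values to zero; such allocations amount to discarding. By translation, revenue equals, up to a constant,
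$$(\text{untranslated payments})-C'\cdot(\text{total unsold})-\Psi,\tag{7}$$
where each variable is evaluated at its bidder's share of her designated item.

A profile is *quiet* if all new bidders have their lowest types. Apart from the new bidders' payments, the terms of (7) are bounded by a polynomial that does not depend on the parameters $\pi$. We take all $\pi$ small enough that restricting these terms to quiet profiles changes their mean by at most $\eta/2$.

**Upper bound.** By Lemma 8, bidder $G$ pays in expectation at most $R_G-Ck_G\mathbb E[\mathrm{osc}_G\mid\text{quiet}]$. The total violation is at most the total unsold plus $\sum_Gk_G\mathrm{osc}_G$. The quiet profiles define a mechanism for the original market. By (6), the mean of (7) is at most its profit plus $\sum_GR_G+\eta$.

**Lower bound.** Take an optimal market mechanism and, at each profile, an exact solution with $\Psi=\Phi(X)$. Serve the original bidders only at quiet profiles. Treat a new bidder $G$ as follows.

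* If a new bidder of higher color is not at her lowest type, $G$ gets nothing.
* Otherwise, if any other new bidder is not at her lowest type, $G$ faces Lemma 8(ii) with $t=0$.
* Otherwise, $G$ faces Lemma 8(ii) with $t$ equal to the value of her variable.

This is truthful. It is feasible because, at a non-quiet profile, only bidders of one color receive items. Choose the parameters $\pi$ color by color, in increasing order, so that the first case costs at most $\eta/2$ in total. There are $O(1)$ colors, so all values remain at most poly. ∎

### 4.2 Letting the cost depend on the bids

Consider a market with values at most $1$. For a value with support $s_1<s_2<\cdots$, its virtual value is
$$\varphi(s_k)=s_k-(s_{k+1}-s_k)\Pr[v>s_k]/\Pr[v=s_k],$$
with $\varphi(s)=s$ at the top of the support.

A **label** is a bit $\lambda=\mathbf 1[v_{ij}\ge\vartheta]$, with $\vartheta$ in the support, for which there are $c\in[-1,1]$ and $1/\mathrm{poly}\le\nu\le1$ such that:

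* $\varphi(v_{ij})\ge c+\nu$ when $\lambda=1$, and $\varphi(v_{ij})\le c-\nu$ when $\lambda=0$;
* all other bidders eligible for $j$ value it at most $c-\nu$.

A **penalty** is defined like a cost, except that each term is charged only when a specified conjunction of labels and negated labels holds. Let $\mathrm{pen}^*$ be the minimum expected penalty of a mechanism. Payments play no role in it.

**Lemma 10.** Given a market with a penalty using poly many labels, and $\eta\ge1/\mathrm{poly}$, one can add a bidder, items and a cost so that the optimal profit is within $\theta\eta$ of $R-\theta\,\mathrm{pen}^*$, where $\theta\ge1/\mathrm{poly}$. The construction, $R$ and $\theta$ depend on the distribution only through the marginals of the labelled values.

*Proof.* Let the labels be $\lambda_1,\dots,\lambda_T$, with $T\ge2$. Label $l$ has item $j_l$, threshold $\vartheta_l$ and constant $c_l$, and we use a common $\nu$. We choose polynomially bounded parameters in the order $W$, $1/\rho$, $A$, $1/p$, each large relative to the preceding ones.

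**The dealer.** Add a bidder, the dealer, with private items of two kinds.

* *Switches* $0,\dots,T$ have value $A$ ("on") or $-A$. Switch $0$ is on with probability $\rho$, and each other switch with probability $1/T$.
* *Memory items* $1,\dots,T$ have value $A/p$ with probability $p$, and $A$ otherwise.

Write $S_l$ and $Y_l$ for her shares of switch $l$ and memory item $l$. She is *calm* if all memory values are $A$. *Context* $l$ is the event that only switch $l$ is on. Context $0$ has probability $\gamma_0\in[\rho/4,\rho]$, and each other context has probability $\Omega(1/T)$.

**The cost.** Below, sums over $j$ range over the original items. Always charge $2\sum_jX_j$. In addition:

* in context $l\ge1$, charge $(2-c_l)(1-X_{j_l})+|Y_l-X_{j_l}|$;
* in context $0$, charge $2\sum_j(1-X_j)$ plus $W$ times the penalty, with $Y$ in place of $\lambda$.

These conditions are read from the shares $S,Y$. To charge $\max(a,0)$ only when certain shares have prescribed $0/1$ values, use $\max(a-C\Delta,0)$. Here $C\ge\max|a|$ is an integer, and $\Delta$ is the $\ell_1$ distance of those shares from the prescribed values, which is affine. The resulting cost is as described when the shares are $0/1$. We take $A$ larger than its Lipschitz constant in $(S,Y)$.

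**Upper bound.** Fix the original bidders' types, and let $Y_l^*$ be the maximum of $Y_l$ over calm dealer types. A calm type pays at most her value for what she gets. A type whose only high memory value is $l$ can imitate the type attaining $Y_l^*$, so pays at most $(A/p)(1-Y_l^*)+O(AT)$. Types with two high memory values contribute $O(AT^3p)$. So the dealer's expected payment is at most
$$R_0-A\,\mathbb E\Big[\sum_l\big|S_l-\mathbf 1[l\text{ on}]\big|+\sum_l(Y_l^*-Y_l)\ \Big|\ \text{calm}\Big]+O(AT^3p),$$
where $R_0=A(T+\mathbb E[\text{number of switches on}])$.

The negative term pays for replacing, in the cost, $S$ by the true switch states and $Y$ by $Y^*$. Up to an error $p\cdot\mathrm{poly}$, we may also assume the dealer is calm. Note that $Y^*$ is the same in all contexts.

In context $l\ge1$, let $v_{ij}$ be the labelled value. The downward incentive constraints in that coordinate give Myerson's inequality $\mathbb E[v_{ij}x_{ij}-u_i]\le\mathbb E[\varphi(v_{ij})x_{ij}]$. Bound the remaining parts of the payments by values. By the definition of a label, the original bidders' expected payments minus the cost are at most
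$$R_l-\nu\,\mathbb E|X_{j_l}-\lambda_l|-\mathbb E|Y_l^*-X_{j_l}|\ \le\ R_l-\nu\,\mathbb E|Y_l^*-\lambda_l|,\tag{8}$$
where $R_l=(\vartheta_l-c_l)\Pr[\lambda_l=1]-(2-c_l)$.

In context $0$, the corresponding quantity is at most a constant plus
$$V-W\,\mathrm{pen}^*+WV'\sum_l\mathbb E|Y_l^*-\lambda_l|.$$
Here $V$ bounds the original bidders' total payment in absolute value, and $V,V'\le\mathrm{poly}$ do not depend on the four parameters. For small $\rho$, the last term, weighted by $\gamma_0$, is absorbed by the losses in (8). Outside all contexts, the quantity is at most zero.

Put $\theta=W\gamma_0$, with $W\ge2V/\eta$, and take $p$ small. The profit is then at most $R-\theta\,\mathrm{pen}^*+\theta\eta$, where $R$ collects the constants.

**Lower bound.** Price each switch at $A$. Price memory item $l$ at $A$ if $\lambda_l=1$, and at $A/p$ otherwise. This earns $R_0$, and gives $Y=\lambda$ whenever the dealer is calm. In context $l\ge1$, offer only item $j_l$ to its labelled bidder, at price $\vartheta_l$. In context $0$, run a mechanism of minimum penalty. Otherwise sell no original items. The profit is at least $R-\theta\,\mathrm{pen}^*-\theta\eta$. ∎

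### 4.3 A hard penalty

Set $\mu=K^{-3}$, $\zeta=K^{-4}$ and $\xi=K^{-22}$.

**Gaps and cuts.** For $y\in\{0,1\}^K$, let $t_y=\sum_k2y_k3^{-k}$ and $I_y=[t_y,t_y+3^{-K}]$. These are the intervals at stage $K$ of the Cantor construction. For $k\le K$, let $G_k(y)$ be the open middle third of the stage-$(k-1)$ interval containing $I_y$. Let $G_{K+1}(y)$ be the interior of $I_y$, and let $G_+=(-1,0)$ and $G_-=(1,2)$. Put $\mathcal K=\{+,-,1,\dots,K+1\}$, $s_k=3^{-k}$ and $s_\pm=s_0=1$.

For $k\in\mathcal K$ and $\omega\in\{0,1\}$, choose a *cut*
$$c_k(y,\omega)=t_y-s_k\beta_k(y,\omega)\in G_k(y)$$
within $s_k/27$ of a prescribed endpoint. For numerical $k$, use the right endpoint if $k\equiv\omega\pmod2$, and the left endpoint otherwise. For $+$ use $0$, and for $-$ use $1$.

At most five digits of $y$ determine $(t_y-\text{endpoint})/s_k$ to within $1/81$. So we can take $\beta_k\in\frac1{81}\mathbb Z\cap[-4,4]$, depending only on $\omega$ and those digits.

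**The hidden set.** For $H\subseteq\{0,1\}^K$, draw $t$ as follows. Pick a uniform $y'$. Take the midpoint of $I_{y'}$ if $y'\in H$, and a random endpoint of $I_{y'}$ otherwise.

**Bidders 2 and 3.** Bidder $i\in\{2,3\}$ has a uniform address $y^i\in\{0,1\}^K$ and a uniform bit $\omega_i$. He has $K$ private items of values $\mu y^i_k$. He shares two items $A_i,B_i$ with bidder 1, and values them at $\mu\omega_i/4$ and $0$. Each of these two values is independently replaced, with probability $\zeta$, by a random sign $\pm1$.

**Bidder 1.** She has the following independent values. Her first three kinds of items are private.

| Item | Ordinary value | Replacement (uniform) |
|---|---|---|
| $0$ | $\mu t$ | $\frac1{648}\mathbb Z\cap[-1,1]$ |
| $k\in\mathcal K$ | $8\mu s_k$ with probability $\xi$, else $0$ | $\pm1$ |
| flag | $0$ or $\mu$, equally likely | none |
| $A_2,B_2,A_3,B_3$ | $-2$ | $-2\pm1$ |

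Each replacement happens independently with probability $\xi^2$.

A type of any bidder is *ordinary* if it can arise without replacements. Bidder 1 is *flagged* if her flag value is $\mu$. Call the joint distribution $D_H$. Let $\bar D$ be its average when each $y$ belongs to $H$ independently with probability $1/K$. Only one marginal depends on $H$, so $\bar D$ is also a product distribution.

**Labels.** The flag and the address bits are labels, with $c=0$. So are the bits $\mathbf 1[v_{1,\pm}>0]$, with $c=4\mu$.

For bidder $i\in\{2,3\}$, the virtual values on $A_i$ are, in order: at most $-1$, then $-\mu/4+O(\zeta)$, then $\mu/4+O(\zeta)$, then $1$. On $B_i$ they are at most $-1$, then $O(\zeta)$, then $1$. Bidder 1 values these items at most $-1$. So these values of bidders 2 and 3 are determined by labels, with $c\in\{0,\pm\frac12\}$.

**The target line.** For ordinary $v_2,v_3$, put $y=y^2\oplus y^3$. For $x\in[0,1]$, let
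$$z_2=\begin{cases}x&\omega_3=0\\1-x&\omega_3=1,\end{cases}\qquad z_3=\begin{cases}1-x&\omega_2=0\\x&\omega_2=1.\end{cases}$$
Define an allocation $\sigma(x)$ for bidder 1, which omits the flag item, by
$$\sigma_0=x,\qquad\sigma_k=\tfrac12+\tfrac18\beta_k(y,\omega_2)\,x,\qquad\sigma_{A_i}=1-z_i,\qquad\sigma_{B_i}=z_i.$$

Let $(t,k)$ denote the ordinary unflagged type whose only positive value in $\mathcal K$ is for item $k$. Her value for $\sigma(1)-\sigma(0)$ is
$$\mu t_y+\mu\big(t-c_k(y,\omega_2)\big).\tag{9}$$

**The penalty.** It has four parts.

* **(P1)** If bidder 1 is flagged and both others are ordinary, charge $\xi^{-5}\sum_j|X_j-\sigma_j(X_0)|$, over $j\in\mathcal K$ and the shared items.
* **(P2)** If bidder 1 is flagged and some other bidder is not ordinary, charge $\xi^{-5}\sum_jX_j$, over the shared items.
* **(P3)** If bidder 1 is unflagged, bidder $i$ values $(A_i,B_i)$ at $(-1,-1)$, and the third bidder is ordinary, charge $\xi^{-3/2}|X_{A_i}+X_{B_i}-1|$.
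* **(P4)** If bidders 2 and 3 are ordinary, charge $\xi^{-1}(1-X_0)$ when $v_{1,+}>0$, and $\xi^{-1}X_0$ when $v_{1,-}>0$.

Each summand depends on $O(1)$ labels, and its coefficients have bounded denominators. So this is a penalty in the sense of Section 4.2.

**Lemma 11.** Under $D_H$, we have $\mathrm{pen}^*=O(|H|2^{-K}+1/K)$.

*Proof.* Bidder 1 gets nothing unless both others are ordinary. In that case, if $y\in H$, she gets $\sigma(0)$. If $y\notin H$, she chooses between $\sigma(0)$ and $\sigma(1)$, where the latter costs $\mu t_y$ more and wins ties.

Call her *clean* if she is ordinary and unflagged, with at most one positive value in $\mathcal K$. When $y\notin H$, no possible $t$ lies in any $G_k(y)$. By (9), the choice $x$ of a clean type therefore depends on $y$ but not on $\omega_2,\omega_3$. This is also true when she has no positive value in $\mathcal K$, since she then compares $t$ with $t_y$.

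Bidder $i\in\{2,3\}$ gets nothing unless bidder 1 is clean and the third bidder is ordinary. In that case he has one option for each address he might report. It gives him the private items indicated by that address, at $\mu/2$ each, and shares $(z_i,1-z_i)$ of $(A_i,B_i)$, computed from bidder 1's resulting choice.

This menu does not depend on his own type. An ordinary type picks his true address, since any other loses at least $\mu/2$ and gains at most $\mu/4$. Constant rebates ensure IR for all bidders.

If bidder 1 is clean and both others are ordinary, the shares fit exactly. Otherwise at most one bidder is served. So the mechanism is feasible.

Parts (P1) and (P2) vanish. Bidder 1 has a replacement, or two positive values in $\mathcal K$, with probability $O(K^2\xi^2)$. Outside this event, (P3) vanishes, and (P4) is charged only if $y\in H$. The total is $O(K^2\xi^{1/2}+|H|2^{-K})$. ∎

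**Lemma 12.** Under $\bar D$, we have $\mathrm{pen}^*\ge1/40$ for large $K$.

*Proof.* Take a mechanism with expected penalty at most $1$.

**Step 1: bidder 1 is near the line at all ordinary types.** For ordinary $v_2,v_3$, let $e(v_2,v_3)$ be the maximum of $|x_{1j}-\sigma_j(x_{10})|$ over all ordinary $v_1$ and all items $j$ in (P1).

Let $\sigma_j'$ be the slope of $\sigma_j$. Start from the flagged type with values $-2$ on the shared items and $0$ on items $0$ and $\mathcal K$. Move it by $\pm(\mathbf e_j-\sigma_j'\mathbf e_0)$. Each of these two *test types* has probability $\Omega(\xi^4)$.

Every ordinary type is within $\ell_1$ distance $O(\mu)$ of the starting type. By weak monotonicity, $\pm(x_{1j}-\sigma_j(x_{10}))$ at an ordinary type is at most the same expression at the corresponding test type, plus $O(\mu)$.

At a test type, (P1) charges for $|X_j-\sigma_j(x_{10})|$. If $j$ is shared with bidder $i$, then $X_j-x_{1j}=x_{ij}$. By monotonicity, this is at most the value of $X_j$ after $v_{ij}$ is raised to $1$, which (P2) charges for. Averaging over ordinary $v_2,v_3$ gives
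$$\mathbb Ee=O(\mu+K\xi/\zeta)=O(K^{-3}).\tag{10}$$

**Step 2: the other bidders take their shares.** Let $\{i,i'\}=\{2,3\}$. For ordinary unflagged $v_1$ and ordinary $v_{i'}$, let $f_i(v_1,v_{i'})$ be the maximum of $(1-x_{iA_i}-x_{iB_i})^+$ over all ordinary $v_i$.

Let $a_i$ be the type with zero address and values $(-1,-1)$. It has only exponentially small probability, so we instead give $a_i$ an independent uniform address. The event that $i$ has values $(-1,-1)$ has probability $\Omega(\zeta^2)$, and conditioned on it his type is distributed as $a_i$. For every address, weak monotonicity gives
$$f_i\le O(K\mu)+|X_{A_i}+X_{B_i}-1|+x_{1A_i}+x_{1B_i},$$
with the right side evaluated at $(v_1,a_i,v_{i'})$.

The absolute value is charged by (P3). Each of the last two terms, say $x_{1j}$, is at most $O(\mu)$ plus the value of $X_j$ when bidder 1 has the starting type of Step 1 moved by $\mathbf e_j$. That type has probability $\Omega(\xi^4)$, and (P2) charges for $X_j$ there.

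Now let $V$ be a random ordinary unflagged type. Suppose it is independent of $v_{i'}$, and its law is at most $O(K/\xi)$ times the law of $v_1$. Averaging the last inequality gives
$$\mathbb Ef_i(V,v_{i'})=O\big(K\mu+K\xi^{1/2}\zeta^{-2}+\xi\zeta^{-2}\big)=O(K^{-2}).\tag{11}$$

**Step 3: the choice on the line barely depends on the bits.** Fix an ordinary unflagged $v_1$ and both addresses. Write $x(\omega_2,\omega_3)$ for $x_{10}$. Feasibility gives $x_{iA_i}\le z_i+e$ and $x_{iB_i}\le1-z_i+e$. Hence $|x_{iA_i}-z_i|\le e+f_i$.

The share $x_{iA_i}$ is nondecreasing in $\omega_i$. By the definition of $z_2$ and $z_3$,
$$x(0,0)\lesssim x(1,0)\lesssim x(1,1)\lesssim x(0,1)\lesssim x(0,0),$$
where each inequality holds up to the errors $e+f_i$ at its two ends. So all four values agree up to $O\big(\sum_{\omega_2,\omega_3}(e+f_2+f_3)\big)$.

**Step 4: the chain.** Given $y$, define the following types.

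* For $1\le k\le K$, overwrite digits $k,\dots,k+3$ of $y$, as far as they exist, by $1,0,0,0$. Let $P_k=(t,k)$, where $t$ is the left endpoint of the resulting interval.
* Define $N_k$ in the same way, using $0,1,1,1$ and the right endpoint.
* Let $P_{K+1}=N_{K+1}=(\text{midpoint of }I_y,\ K+1)$.
* Independently of everything else, let $P_0=(t,+)$ with $t$ a uniform left endpoint in $[0,\frac1{27}]$. Let $N_0=(t,-)$ with $t$ a uniform right endpoint in $[\frac{26}{27},1]$.

For $1\le k\le K$, the point $P_k$ lies to the right of $G_k(y)$ and $N_k$ to its left, each within $s_k/27$. Consider the chain
$$P_0\to P_1\to\dots\to P_{K+1}=N_{K+1}\to\dots\to N_1\to N_0.$$

Put $\ell(t,k)=t-c_k(y,\omega_2)$. For $0\le k\le K$:

* if $\omega_2\equiv k$, then $\ell(P_k)\le\frac2{27}s_k$ and $\ell(P_{k+1})\ge\frac{26}{81}s_k$;
* if $\omega_2\not\equiv k$, then $\ell(N_{k+1})\le-\frac{26}{81}s_k$ and $\ell(N_k)\ge-\frac2{27}s_k$.

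So for a suitable $\omega_2$, each step increases (9) by at least $\mu s_k/5$. Its two types are at $\ell_1$ distance $O(\mu s_k)$. By the step rule, $x_{10}$ decreases by at most $O(e)$ in that step. Step 3 lets us change the bits between steps.

Now average over the addresses. Each chain type has law at most $O(K/\xi)$ times that of $v_1$ under $\bar D$. The factor $K$ is needed only for the midpoint. Since $y=y^2\oplus y^3$, each chain type is independent of $v_2$, and also independent of $v_3$. So (10) and (11) apply. Summing over the $O(K)$ steps gives
$$\mathbb E\,x_{10}(P_0)\le\mathbb E\,x_{10}(N_0)+O(1/K).$$

The types $P_0$ and $N_0$ are independent of $(v_2,v_3)$. Each has law at most $(32+o(1))/\xi$ times that of $v_1$. Hence (P4) contributes at least $1/32-o(1)$. ∎

### 4.4 Completing the proof

Apply Lemma 10 with $\eta=1/K$, then Lemma 9 with error $\theta/K$, and rescale all values into $[0,1]$. The value of item $0$ is not labelled, so the construction is the same for $\bar D$ and for every $D_H$. Keep these names for the resulting auction instances.

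By Lemmas 11 and 12, there is $\varepsilon\ge1/\mathrm{poly}$ such that
$$\mathrm{OPT}(D_H)\ge\mathrm{OPT}(\bar D)+2\varepsilon\qquad\text{whenever }|H|\le2^{K+1}/K.$$

Draw $H$ at random as in the definition of $\bar D$. The size condition holds with probability $1-o(1)$. Give the learner $N\le2^{K/2}$ samples. Also reveal the index $y'$ behind each sample, and whether it lies in $H$. The remaining memberships are still independent, with their original law.

Fix the learner's output and normalize it, which only raises revenue. Its revenue on $D_H$ is an average of $2^K$ numbers in $[0,m]$, one for each $y'$, each depending only on whether $y'\in H$. The conditional mean of this revenue is within $mN2^{-K}$ of its revenue on $\bar D$, which is at most $\mathrm{OPT}(\bar D)$. The conditional variance is at most $m^22^{-K}$.

So with probability $1-o(1)$, the output earns less than $\mathrm{OPT}(D_H)-\varepsilon$. The same then holds for some fixed $H$. The numbers of bidders and items, and $1/\varepsilon$, are at most $K^C$ for a constant $C$. Take $K=\lfloor n^{1/C}\rfloor$ and pad with bidders and items of value zero. ∎

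## 5. Exact Bayesian truthfulness: proof of Theorem 4

We use a continuity theorem of Brustle, Cai and Daskalakis [BCD, Table 1]. It implies the following. If two product distributions on $[0,2]^d$ can be coupled with $\Pr[\|v-v'\|_1>\alpha]\le\alpha\le1$, then their optimal BIC and IR revenues differ by at most $\mathrm{poly}(n,m)\,\alpha^{1/4}$.

The plan is to fix a truthful interim rule using one batch of samples, and to implement it exactly using a second batch. The second step uses exchangeability of bids and samples, as in the replica method of [HKM], but one coordinate at a time.

Let $s$ be small, $\kappa=s^2$ and $\tau=4ds$. Let $Z$ be uniform on $[0,s]^d$, and write $P^+$ for the law of $v+Z$ when $v\sim P$. Each marginal of $P^+$ has density $(F(z)-F(z-s))/s$. So for product distributions on $[0,1]^d$,
$$P,P'\text{ are }2\kappa\text{-close}\quad\Longrightarrow\quad\mathrm{TV}(P^+,P'^+)\le\tau.\tag{12}$$
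Each batch has $N=O(\kappa^{-2}\log(d/s))$ samples.

**First batch.** Let $\hat D$ be the product of the empirical marginals. Choose a BIC and IR auction on $[0,2]^d$ whose revenue on $\hat D^+$ is within $s$ of optimal. Let $x$ be its allocation rule. Let $y_i$ and $\pi_i\in[0,2m]$ be its interim allocations and normalized interim payments. Define
$$x^+(v)=\mathbb E\,x(v+Z),\qquad y_i^+(v_i)=\mathbb E\,y_i(v_i+Z_i),$$
$$\pi_i^+(v_i)=\mathbb E\big[\pi_i(v_i+Z_i)-Z_i\cdot y_i(v_i+Z_i)\big].$$
By translation, $(y_i^+,\pi_i^+)$ is a truthful single-bidder rule. Normalize it, so that $0\le\pi_i^+(v_i)\le v_i\cdot y_i^+(v_i)$.

**Second batch.** For each coordinate, pool the bid with the $N$ fresh samples of that coordinate. Let $E_{ij}$ be the uniform distribution on this multiset, and let $E_{-i}=\prod_{k\ne i}\prod_jE_{kj}$.

Bidder $i$ gets and pays nothing unless $E_{-i}$ is $2\kappa$-close to $\hat D_{-i}$. If it is, then (12) gives
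$$a_{ij}:=\tau+\mathbb E_{w\sim E_{-i}}\,x_{ij}^+(v_i,w)\ \ge\ y_{ij}^+(v_i).$$
In that case give her item $j$ with probability
$$\frac{x_{ij}^+(v)+\tau}{1+n\tau}\cdot\frac{y_{ij}^+(v_i)}{a_{ij}}.$$
These probabilities sum over $i$ to at most $1$. Charge her the fraction $\pi_i^+(v_i)/(v_i\cdot y_i^+(v_i))$ of her reported value for what she receives, with $0/0=0$. This is IR.

**Incentives.** Condition on the first batch and on the other bidders' unordered pools. Whether $i$ is served is now fixed, regardless of her bid. By exchangeability and independence, the honest bids $v_{-i}$ have conditional law exactly $E_{-i}$. So her conditional interim rule is either zero or exactly
$$(y_i^+,\pi_i^+)/(1+n\tau).$$
Both rules are truthful. The mechanism is therefore exactly BIC, even when the first batch is inaccurate.

**Revenue.** By DKW, with probability at least $1-s$, the first batch and all pools are $\kappa$-close to the true marginals. When $\hat D$ is $\kappa$-close to $D$, (12) gives
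$$\mathbb E_D\,\pi_i^+\ge\mathbb E_{\hat D^+}\,\pi_i-2m\tau-ms.$$
In that case $D$ and $\hat D^+$ also admit a coupling with $\alpha=4ds$. By the continuity theorem, the total expected loss is at most $\mathrm{poly}(n,m)\,s^{1/4}$. Take $s=\varepsilon^4/\mathrm{poly}(n,m)$. ∎

## 6. What remains open

Theorem 2 uses a growing number of bidders and items. I do not know whether $\mathrm{poly}(1/\varepsilon)$ samples suffice for arbitrary bounded marginals when $n$ and $m$ are fixed. The correct exponents in Theorem 1 are also open, as is Theorem 4 for non-additive valuations.
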